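# Symplectic Khovanov cohomology is Khovanov homology over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symplectic arc algebra is formal over $\mathbb Z$. We deduce the Seidel–Smith conjecture over every coefficient ring, and recover the absolute Jones grading. This extends the theorems of Abouzaid–Smith and Cheng, which require a field of characteristic zero.

## 1. Introduction

Let $\kappa$ be the oriented closure of a braid $\beta\in Br_n$ of writhe $w$. Seidel and Smith [SS] defined
$$Kh^k_{symp}(\kappa)=HF^{k+n+w}(L,(\beta\times 1)L),$$
where $L\cong(S^2)^n$ is a Lagrangian in a nilpotent slice. They conjectured that, over $\mathbb Z$, this group is $\bigoplus_{i-j=k}Kh^{i,j}(\kappa)$.

**Previous results.**

- Abouzaid and Smith [AS1, AS2] proved the conjecture over fields of characteristic zero. They also constructed an endomorphism $\Phi$ of $Kh_{symp}$, defined up to adding a scalar.
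- Cheng [Ch] proved, in characteristic zero, that the generalized eigenvalues of $\Phi$ recover the Jones grading as $-j+c$. The constant $c$ was left undetermined.
- Mak and Smith [MS] extended the underlying formality theorem to all two-block slices, again in characteristic zero.
- LePage and Shende [LS] obtained integral Khovanov homology from Aganagic's construction. That is a different Floer theory, on a different space.

To my knowledge, the Seidel–Smith conjecture has remained open over $\mathbb Z$ and in every positive characteristic. The formality criterion of [AS1] requires inverting all primes, and the extended arc algebras are not intrinsically formal [BW].

**New results.** Fix $n\ge1$. For $m\ge 2n$, let $\mathcal F_m$ be the integral Fukaya category of cup-diagram Lagrangians in the $(n,m-n)$ slice. Let $A_m$ be the corresponding arc algebra. Thus $\mathcal F_{2n}$ is the symplectic arc algebra and $A_{2n}$ is Khovanov's arc algebra.

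**Theorem A.** *For all $m\ge 2n$, $\mathcal F_m$ is quasi-isomorphic to $A_m$ over $\mathbb Z$.*

A *formality map* over $\Bbbk$ is an object-preserving quasi-isomorphism $\mathcal F_{2n}\otimes\Bbbk\to A_{2n}\otimes\Bbbk$. Write $\mathrm{lk}(\kappa)$ for the sum of the pairwise linking numbers of $\kappa$.

**Theorem B.**

1. *For every commutative ring $R$,*
$$Kh^k_{symp}(\kappa;R)\cong\bigoplus_{i-j=k}Kh^{i,j}(\kappa;R).$$
2. *Let $\Bbbk$ be $\mathbb Z$ or any field. A formality map determines a relative weight grading $r$ on $Kh_{symp}(\kappa;\Bbbk)$. It has a unique normalization satisfying*
$$\sum_{k,r}(-1)^k\,\big(r+3\,\mathrm{lk}(\kappa)\big)\operatorname{rank}Kh^{k,r}_{symp}=0,$$
*and with this normalization $Kh_{symp}^{\,i-j,\,-j}(\kappa;\Bbbk)\cong Kh^{i,j}(\kappa;\Bbbk)$.*
3. *The increasing filtration by weight is independent of the formality map.*
4. *Over a field of characteristic zero, $\Phi$ is diagonalizable. For a suitable formality map it acts on Jones degree $j$ by $-j+c$, where*
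$$c=\operatorname{str}(\Phi)/\chi(Kh_{symp})+3\,\mathrm{lk}(\kappa).$$

Part 4 is Cheng's theorem with the constant determined. We do not use his theorem in the proof.

The main new ingredient concerns the extended arc algebra $K_m$. Write $HH^{d,j}$ for Hochschild cohomology of arity $d$ and internal degree $j$.

**Theorem C.** *Given $n$ and $d\ge3$, the group $HH^{d,2-d}(K_m;\mathbb Z)$ is torsion-free for all sufficiently large $m$.*

The strategy is to keep $n$ fixed and add marked points. The obstructions to formality are torsion, by the known result in characteristic zero. They factor through the groups in Theorem C, so they vanish.

Controlling formality through torsion in Hochschild cohomology is an idea of Kaledin and Lunts. Lemma 3.2(a) is an analogue of Soergel's Struktursatz. The vector fields in §3.3 are those used by Khovanov and Rozansky for their Witt algebra action. The results we quote are stated in §2, §4.1 and §6.

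## 2. Arc algebras

We regard algebras with distinguished idempotents as categories, and write $A_{ab}=e_aAe_b=\mathrm{Hom}(b,a)$.

### 2.1. The algebras $A_m$

A *cup diagram* on $\{1,\dots,m\}$ consists of $n$ arcs ("cups") and $m-2n$ vertical rays. These are disjoint, lie in the upper half-plane, and use each point once.

For $m=2n$, Khovanov [Kh] defines $A_{ab}$ as a tensor product of copies of $\mathbb Z[x]/x^2$, one for each circle of $a\cup\bar b$, with $\deg x=2$. Multiplication is given by the associated TQFT.

For general $m$, close the rays by nested arcs to $m-2n$ new points on the left. In Khovanov's algebra on these closures, let $\xi_j$ be the central element acting by $x$ at the $j$th new point. Then $A_m$ is the quotient by the $\xi_j$ and by all $A_{ab}$ for which a line of $a\cup\bar b$ joins two rays of $a$. It has the following properties [BS1].

**(A1)** $A_{ab}$ is free, with basis indexed by the $n$-sets containing exactly one end of each cup of $a$ and of $b$. We have $A_{aa}=\mathbb Z[x_\gamma]/(x_\gamma^2)$, where $\gamma$ runs over the cups of $a$. A nonzero $A_{ab}$ is generated, over either $A_{aa}$ or $A_{bb}$, by an element $1_{ab}$ of degree $n-\#\{\text{circles}\}$. The pairing $A_{ab}\times A_{ba}\to(A_{aa})_{2n}=\mathbb Z$ is perfect. In particular $1_{ab}1_{ba}$ is primitive.

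**(A2)** Call $a,b$ *adjacent* if they differ by one surgery, either between two cups or between a cup and a ray. The elements $g_{ab}=1_{ab}$ for adjacent pairs form a basis in degree one. We have $g_{ab}g_{ba}=\sum x_\gamma$, summed over the cups of $a$ that are not in $b$. For $a\ne c$, the product $g_{ab}g_{bc}$ equals $1_{ac}$ whenever $A_{ac}\neq0$.

Adding a ray on the right makes $A_m$ a full subcategory of $A_{m+1}$. Put $A=\bigcup A_m$. It is *locally finite*: for each $a$, only finitely many $A_{ab}$ are nonzero.

Recording the left ends of the cups identifies the objects of $A$ with the $n$-sets $\lambda=\{\lambda_1<\dots<\lambda_n\}$ of positive integers. Order these componentwise and put $\ell(\lambda)=\sum(\lambda_i-i)$. All degrees in $A_{\lambda\mu}$ have the parity of $\ell(\lambda)+\ell(\mu)$.

### 2.2. The algebras $K_m$

The extended arc algebra is
$$K_m=A/(e_\lambda:\lambda_n>m).$$
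It is free over $\mathbb Z$ and contains $A_m$ as a full subcategory. Its largest object is $o=\{m-n+1,\dots,m\}$, and we put $N=\ell(o)=n(m-n)$.

Over a field $\Bbbk$, write $K=K_m\otimes\Bbbk$. Let $P(\lambda)$, $\Delta(\lambda)$, $\mathsf L(\lambda)$ be its projective, standard and simple modules, generated in degree zero. The shift $\langle s\rangle$ raises degrees by $s$.

**(K1)** [BS1; BS2, §5] Over any field, $K$ is quasi-hereditary and Koszul, and it has an anti-involution fixing the idempotents. Each $\Delta(\mu)$ has a linear projective resolution. The polynomials
$$p_{\mu\lambda}(q)=\sum_i q^i\dim\mathrm{Ext}^i(\Delta(\mu),\mathsf L(\lambda))$$
are independent of the field. They are nonzero exactly when $\mu\le\lambda$, and $p_{\mu o}=q^{N-\ell(\mu)}$.

**(K2)** [BS2, §4] Let $K'$ be the algebra for $(n-1,m-2)$. For each $\lambda\ne o$ there is an exact cup functor from $K'$-modules to $K$-modules taking some $P(\lambda')$ to $P(\lambda)$. It has an exact left adjoint $\cap$, and:

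- $\cap\mathsf L(\mu)$ is zero or of the form $\mathsf L(\mu')\langle-2\rangle$, and $\cap\mathsf L(o)=0$;
- $\cap\Delta(\mu)$ is zero or of the form $\Delta(\mu')\langle-1\rangle$ or $\Delta(\mu')\langle-2\rangle$.

**(K3)** Let $B=\mathrm{Ext}_K^*(K_0,K_0)$ be the Koszul dual, with simple modules $S_\lambda$. For a $K$-module $U$, put $U^!=\mathrm{Ext}^*_K(U,K_0)$. By (K1) and [ADL], $B$ is quasi-hereditary with standard modules $\Delta(\mu)^!$. So $B$ has a chain of ideals whose sections are $\Delta(\mu)^!\otimes\Delta(\mu)^{!,op}$, one for each $\mu$.

**(K4)** [St; BGS, §3] Over $\mathbb C$, $K$-modules are the Schubert-constructible perverse sheaves on $Gr(n,m)$, and
$$B\cong\mathrm{End}_H\Big(\bigoplus_\lambda IH^*(X_\lambda)\Big).$$
Here $H=H^*(Gr(n,m))$ and $X_\lambda=\{V:\dim V\cap\mathbb C^{\lambda_i}\ge i\text{ for all }i\}$. The grading of $IH^*$ is centred at zero.

By (K1) and local finiteness, $A$ is generated in degrees zero and one, and is quadratic over every field.

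For $M\geq m$, the algebra $K_m$ is the quotient of $K_M$ by an ideal in a heredity chain. Hence, over any field, $K_m\otimes^{\mathbb L}_{K_M}K_m=K_m$. In particular, Ext groups between $K_m$-modules can be computed over $K_M$.

**Lemma 2.1.** *Over $\mathbb Z$ we have $HH^*(K_m)\cong HH^*(A,K_m)$, and these groups vanish in large arity. Given $m$ and $d$, the restriction $HH^d(A_M)\to HH^d(A_m)$ factors through $HH^d(K_m)$ for all large $M$.*

*Proof.* By local finiteness, cochains of bounded arity on $A$ with values in $K_m$ involve only finitely many objects. For large $M$ they are therefore the same as cochains on $A_M$, or on $K_M$, with values in $K_m$.

The map $HH^*(K_m)\to HH^*(K_M,K_m)$ is an isomorphism over every field, by the preceding paragraph. The cochain groups are finitely generated and free, so it is an isomorphism over $\mathbb Z$. The factorization is
$$HH^d(A_M)\to HH^d(A_M,K_m)\cong HH^d(K_m)\to HH^d(A_m).$$

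Finally, the global dimension of a quasi-hereditary algebra is bounded in terms of its number of simple modules. This gives vanishing in large arity uniformly over all fields, and hence over $\mathbb Z$. ∎

## 3. Proof of Theorem C

Put $e=e_o$ and $C=eBe$, and let $Z$ be the centre of $B$.

The quadratic dual $B_{\mathbb Z}$ of $K_m$ specializes to $B$ over every field. By (K1) and (K3), the graded dimension of $B$ is independent of the field, so $B_{\mathbb Z}$ is free. Over $\mathbb C$ we have $C=H$. Hence $C$ is commutative over every field, with the graded dimension of $H$.

### 3.1. A double centralizer property

In this subsection $\Bbbk$ is any field.

**Lemma 3.1.** *For $\lambda\neq o$ and all $\mu$,*
$$\mathrm{Hom}_B(S_\lambda,B)=\mathrm{Ext}^1_B(S_\lambda,B)=\mathrm{Hom}_B(S_\lambda,\Delta(\mu)^!)=0 .$$
*The socle of $Be$ is a single copy of $S_o$.*

*Proof.* Let $U$ be a $K$-module with a linear resolution. That resolution computes $\mathrm{Ext}_K(U,P(\lambda))$ by the Koszul complex $\bigoplus_\nu e_\nu U^!\otimes e_\nu Ke_\lambda$. The Koszul resolution of $S_\lambda$ computes $\mathrm{Ext}_B(S_\lambda,U^!)$ by the same complex. So
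$$\mathrm{Ext}^s_B(S_\lambda,U^!)\cong\bigoplus_{i+j=s}\mathrm{Ext}^i_K(U,P(\lambda))_j .\tag{1}$$
In particular, the right side vanishes for $s<0$.

For $\lambda\ne o$, (K2) gives $\mathrm{Ext}_K(U,P(\lambda))=\mathrm{Ext}_{K'}(\cap U,P(\lambda'))$. Apply the preceding observation to $K'$. It shows that (1) vanishes for $s<2$ when $U$ is simple, and for $s<1$ when $U$ is standard. Since $\mathsf L(\mu)^!=Be_\mu$, this proves the first assertion.

Since $\cap\mathsf L(o)=0$, every cohomology module of $X=R\mathrm{Hom}_K(\mathsf L(o),K)$ is a sum of copies of the simple right module at $o$. The functor $R\mathrm{Hom}_K(-,K)$ is a duality of bounded derived categories. Hence $X$ has no negative self-extensions, and $\mathrm{End}(X)=\Bbbk$.

If $X$ had cohomology in two degrees, a nonzero map from its top cohomology to its bottom cohomology would give a negative self-extension. So the total cohomology of $X$ is one-dimensional. Now (1) shows that $Be$ has simple socle. ∎

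**Lemma 3.2.**

(a) *Right multiplication gives $B^{op}\cong\mathrm{End}_C(eB)$. The map $z\mapsto ze$ is an isomorphism $Z\cong C$.*

(b) *The image of $Z_{2j}$ in $e_\lambda Be_\lambda$ has dimension at least $\#\{\mu\le\lambda:\ell(\mu)=j\}$.*

*Proof.* (a) The kernel and cokernel of $Be\otimes_CeB\to B$ are killed by $e$. By Lemma 3.1, applying $\mathrm{Hom}_B(-,B)$ to this map gives an isomorphism. That is the first claim.

Since $C$ is commutative, left multiplication by $c\in C$ is a central element of $\mathrm{End}_C(eB)$. This gives the inverse of $z\mapsto ze$.

(b) Suppose $0\ne c\in C$ and $C_{>0}\,c=0$. Then $Bc$ contains the socle of $Be$, while $eBc=\Bbbk c$. So $c$ spans that socle. Thus $C$ has one-dimensional socle, and the pairing $C_{2j}\times C_{2N-2j}\to C_{2N}$ is perfect.

Put $I=eBe_\lambda Be$. Fix $\mu\le\lambda$, and let $J/J'$ be the section of (K3) indexed by $\mu$. By (K1), $e(J/J')e$ is a line in degree $2N-2\ell(\mu)$.

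The submodule $Be_\lambda\Delta(\mu)^!$ is nonzero, because $p_{\mu\lambda}\ne0$. By Lemma 3.1 it contains a copy of $S_o$, so it contains the line $e\Delta(\mu)^!$. Therefore $eBe_\lambda Je\subset I\cap J$ maps onto $e(J/J')e$. It follows that
$$\dim I_{2N-2j}\ge\#\{\mu\le\lambda:\ell(\mu)=j\}.$$
A central element that kills $e_\lambda$ also kills $I$. The perfect pairing now gives (b). ∎

### 3.2. The centre consists of symmetric polynomials

Fix $T\ge2$. Call $\lambda$ *$T$-separated* if $\lambda_1$, $m-\lambda_n$ and all the gaps $\lambda_{i+1}-\lambda_i$ exceed $2T+3$. Such $\lambda$ exist when $m$ is large.

Within $T$ steps of such a $\lambda$, every cup joins consecutive points. The only arrows are $u_i$ and $d_i$, which move the $i$th cup one step right or left. In $K_m$ these arrows commute and have square zero.

The dual arrows in $B_{\mathbb Z}$, which we denote by the same letters, therefore satisfy only the relations that distinct letters anticommute. Put $z_i=d_iu_i$. In degrees at most $T$ we obtain
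$$e_\lambda B_{\mathbb Z}e_\lambda=\mathbb Z[z_1,\dots,z_n].\tag{2}$$
In the same range, the morphism spaces containing $u_ie_\lambda$ and $e_\lambda d_i$ are $u_i\mathbb Z[z]$ and $\mathbb Z[z]d_i$.

**Lemma 3.3.** *After changing the signs of some $z_i$, the map $\pi:Z\to e_\lambda Be_\lambda$ is an isomorphism onto $\Bbbk[z]^{\mathfrak S_n}$ in degrees at most $T$, for every field $\Bbbk$.*

*Proof.* *Step 1: injectivity.* If $2j\le T$, every $\mu$ with $\ell(\mu)=j$ satisfies $\mu\le\lambda$. The number of these $\mu$ is $\dim Z_{2j}$. So $\pi$ is injective in this range, over every field, by Lemma 3.2(b).

*Step 2: the image over $\mathbb C$.* For any $\nu$, the variety $X_\nu$ has the resolution
$$\widetilde X_\nu=\{V_1\subset\dots\subset V_n:\ \dim V_i=i,\ V_i\subset\mathbb C^{\nu_i}\}.$$
Put $y_i=c_1((V_i/V_{i-1})^*)$. The centre $H$ acts on $H^*(\widetilde X_\nu)$ by the symmetric polynomials in the $y_i$.

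The fibre over the Schubert cell $\mu$ has dimension $\#\{i<j:\mu_j\le\nu_i\}$. The cell has codimension $\sum(\nu_j-\mu_j)$. If all gaps of $\nu$ are at least three, the codimension is at least three times the fibre dimension. The resolution is then small, and $IH^*(X_\nu)=H^*(\widetilde X_\nu)$.

Lowering $\lambda_i$ by one cuts out a divisor in $\widetilde X_\lambda$ of class $y_i$. Its restriction and Gysin maps are $H$-linear of degree one, so they are multiples of arrows of $B$. Their composite is multiplication by $y_i$. Hence $y_i=\epsilon_iz_i$ with $\epsilon_i\in\mathbb C^*$, and the image of $\pi$ consists of the symmetric polynomials in the $\epsilon_iz_i$.

*Step 3: the $\epsilon_i$ agree up to sign.* Repeat the construction of $A_M$ with Lee's Frobenius algebra $\mathbb C[h,x]/(x^2-h^2)$, where $\deg h=2$. Set $\xi_j=(-1)^jh$ and divide by the $h$-torsion.

If a line joins two rays of $a$, their indices have opposite parity, so the corresponding morphism space is torsion. Otherwise the new points lie on distinct circles, and the morphism space is free. We therefore obtain a flat deformation of $A_M\otimes\mathbb C$.

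Its first-order term is a class in $HH^{2,-2}$. For large $M$, Lemma 2.1 transfers it to $HH^{2,-2}(K)$. The image of this class in $\mathrm{Ext}^2_K(K_0,K_0)=B_2$ is central. As a functional on the quadratic relations of $K$, it records the coefficient of $h$ in each deformed relation.

At $\lambda$, the two loops that move the $i$th cup and return it deform to $x_i+h$ and $x_i-h$, because they involve consecutive rays. So $\pi$ sends this central element to $2\sum\pm z_i$. By Step 2, this is a multiple of $\sum\epsilon_iz_i$. After changing signs, all the $\epsilon_i$ are therefore equal.

*Step 4: integrality.* The centre is the kernel of a linear map defined over $\mathbb Z$, and its dimension is independent of the field. So $Z(B_{\mathbb Z})\otimes\Bbbk=Z$.

By Step 1, the image of $Z(B_{\mathbb Z})_{2j}$ in $\mathbb Z[z]$ is saturated for $2j\le T$. By Steps 2 and 3, its complex span is the space of symmetric polynomials of that degree. Hence it consists of exactly the integral symmetric polynomials of that degree. Tensoring with $\Bbbk$ finishes the proof. ∎

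**Corollary 3.4.** *For every $m$ and every field, $Z$ is generated in degrees at most $2n$.*

*Proof.* Let $B^{(M)}$ be the Koszul dual of $K_M$, for $M\gg m$. Then $e_oB^{(M)}e_o=C$, where $o$ still denotes the largest object of $K_m$. By Lemma 3.2(b), the image of $Z(B^{(M)})$ in $C$ has dimension at least $\binom mn=\dim C$. So it is all of $C$.

By Lemma 3.3, for large $M$ the ring $Z(B^{(M)})$ agrees with $\Bbbk[z]^{\mathfrak S_n}$ through degree $2N$. The latter is generated by the elementary symmetric polynomials. ∎

### 3.3. Counting derivations

Let $W_s$ be the space of $\mathfrak S_n$-invariant vector fields $\sum f_iz_i\partial_i$, with each $f_i$ homogeneous of polynomial degree $s$. Taking $f_1$ identifies $W_s$ with the degree $s$ part of $\Bbbk[z]^{\mathfrak S_{n-1}}$. So $\dim W_s$ is independent of the field.

**Proposition 3.5.** *Let $s\ge0$, and let $m$ be large in terms of $n$ and $s$. For every field $\Bbbk$,*
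$$\dim HH^{1,2s}(B_\Bbbk)\le\dim W_s\le\dim HH^{1,2s}(B_{\mathbb C}).$$

*Proof.* *Upper bound.* Choose a $T$-separated $\lambda$ with $T=2n+2s$. Every class is represented by a derivation $\delta$ of degree $2s$ that kills the idempotents. Put $\bar\delta=\sum\delta(z_i)\partial_i$.

We have $\delta(u_i)\in u_i\Bbbk[z]$ and $\delta(d_i)\in\Bbbk[z]d_i$. So $z_i$ divides $\delta(z_i)$.

Derivations preserve the centre. By Lemma 3.3, $\bar\delta$ therefore sends each elementary symmetric polynomial to a symmetric polynomial. Thus $\bar\delta$ agrees with each of its $\mathfrak S_n$-conjugates on the elementary symmetric polynomials. Their Jacobian is the Vandermonde determinant, which is nonzero in every characteristic. Hence $\bar\delta$ is invariant, and $\bar\delta\in W_s$.

Suppose $\bar\delta=0$. By Lemma 3.3, $\delta$ kills $Z$ in degrees at most $2n$. By Corollary 3.4 it kills all of $Z$, and hence $C=Ze$. So $\delta$ is $C$-linear on $eB$.

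By Lemma 3.2(a), there is $b\in B$ with $\delta(y)=yb$ for all $y\in eB$. For $b'\in B$, the Leibniz rule gives $y\,\delta(b')=y(b'b-bb')$. Since $eB$ is faithful, $\delta$ is inner. This proves the upper bound.

*Lower bound.* Work over $\mathbb C$, and write the elements of $W_s$ in the variables $y_i$. Each is a combination of the fields $\Theta_t=\sum y_i^{t+1}\partial_i$, $0\le t<n$, with symmetric coefficients.

The variety $\widetilde X_\nu$ is a tower of projective bundles, and $H^*(\widetilde X_\nu)=\mathbb C[y]/I_\nu$. The ideal $I_\nu$ is generated by the complete symmetric polynomials $h_r(y_1,\dots,y_i)$ with $r>\nu_i-i$.

Let $p_l$ denote the power sums in $y_1,\dots,y_i$. Differentiating the generating function of the $h_r$ gives
$$\Theta_th_r=(r+t)h_{r+t}-\sum_{l=1}^tp_l\,h_{r+t-l}.$$
So every $\theta\in W_s$ preserves every $I_\nu$. In particular $\theta$ acts on $H$, which is the image of $\mathbb C[y]^{\mathfrak S_n}$ in $H^*(\widetilde X_o)$.

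By the decomposition theorem, $IH^*(X_\nu)$ is a graded $H$-module summand of $H^*(\widetilde X_\nu)$. Projecting $\theta$ to these summands gives an operator $\nabla$ on $\bigoplus IH^*(X_\nu)$ such that
$$\nabla(fv)=\theta(f)v+f\nabla v\qquad(f\in H).$$
By (K4), $[\nabla,-]$ is a derivation of $B$ that restricts to $\theta$ on the centre $H$.

For $m-n\ge n+s$, a nonzero $\theta$ acts nontrivially on $H$. Inner derivations act trivially on the centre. This proves the lower bound. ∎

*Proof of Theorem C.* For odd $d$, all cochains of internal degree $2-d$ vanish by parity. So let $d=2s+2$.

Over a field, Koszul duality gives $HH^{i,j}(K)\cong HH^{i+j,-j}(B)$ [Ke]. Indeed, both sides are computed by the same Koszul complex; by parity, the sign conventions on the two sides agree. Proposition 3.5 therefore gives, for all primes $p$ at once,
$$\dim HH^{d-1,2-d}(K_m;\mathbb F_p)\le\operatorname{rank}HH^{d-1,2-d}(K_m;\mathbb Z).$$
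By universal coefficients, $p$-torsion in $HH^{d,2-d}(K_m;\mathbb Z)$ would make the left side strictly larger than the right. ∎

## 4. The integral Floer cohomology algebra

### 4.1. Geometric input

Let $\Sigma_m=\{uv=\prod_{j=1}^m(z-j)\}$. Let $Y_{n,m}\subset\mathrm{Hilb}^n(\Sigma_m)$ consist of the subschemes whose projection to the $z$-plane has length $n$. This is the smooth fibre of the $(n,m-n)$ slice [Ma].

An arc $\gamma$ joining two marked points defines a sphere $\{|u|=|v|,\ z\in\gamma\}$ in $\Sigma_m$. A system $\alpha$ of $n$ disjoint arcs defines the product $L_\alpha$ of these spheres. It is Lagrangian for an exact Kähler form that is the product form away from the diagonal [Ma, AS1].

The category $\mathcal F_m$ is the full subcategory of the integral Fukaya category of $Y_{n,m}$ on the $L_a$, for cup diagrams $a$. We use the following known results.

**(F1)** [SS, Ma, MS] The group $Br_m$ acts by parallel transport, and $\beta L_\alpha\cong L_{\beta\alpha}$ up to shift. Isotopies of arcs preserve $L_\alpha$ up to isomorphism and shift. For $m=2n$, so do handleslides. Write $\tau_i$ for the $i$th positive fibred Dehn twist.

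**(F2)** [AS2] Over $\mathbb Z$, $H^*\mathcal F_{2n}\cong A_{2n}$. If $a$ contains the cup $(i,i+1)$, then $\tau_iL_a\cong L_a[-1]$. Otherwise let $b$ be the adjacent diagram containing that cup. Then, over $\mathbb Q$,
$$\tau_iL_a\cong\mathrm{Cone}(g_{ab}:L_b[-1]\to L_a).\tag{3}$$

**(F3)** [MS] For suitable gradings of the $L_a$, there is a quasi-isomorphism $\mathcal F_m\otimes\mathbb Q\simeq A_m\otimes\mathbb Q$ taking $L_a$ to $a$. This is the restriction to closed Lagrangians of their identification and formality theorems for the extended symplectic arc algebra. They compute in a cylindrical model of the Fukaya category; see their §4 for the comparison with the usual model.

**(F4)** Products of Lagrangians define a cohomologically fully faithful Künneth $A_\infty$-bifunctor [GPS]. Over any field, the Dehn twist in a Lagrangian sphere $S$ sends $L$ to $\mathrm{Cone}(HF^*(S,L)\otimes S\to L)$ [Se, §17].

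**Lemma 4.1 (locality).** *Consider finitely many arc systems contained in a union of disjoint closed discs $D_j$. Suppose $D_j$ contains $m_j$ marked points and $n_j$ arcs of each system. Then the $A_\infty$-category of these Lagrangians in $Y_{n,m}$ is quasi-isomorphic to that of the corresponding product Lagrangians in $\prod Y_{n_j,m_j}$.*

*Proof.* By Runge's theorem, there is a polynomial $q$ such that $\{|q|<1\}$ is a small neighbourhood of $\bigcup D_j$. On either ambient space, let $\rho$ be the maximum of $|q(z)|$ over the support of a subscheme. This function is continuous and plurisubharmonic. Let $W$ be the component of $\{\rho<1\}$ containing the Lagrangians. It is Stein.

Choose all perturbations to be supported in a compact subset of $W$. By the maximum principle, all Floer polygons remain in $W$.

Near $D_j$, the factors of $\prod(z-l)$ belonging to the other marked points have a holomorphic square root $f$. The maps $(u,v)\mapsto(u/f,v/f)$ identify the two versions of $W$ biholomorphically. They preserve the Lagrangians and the holomorphic volume forms.

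The two Kähler forms are joined by a linear path of exact Kähler forms. Along this path our simply connected submanifolds remain exact Lagrangians. A plurisubharmonic exhaustion of $W$ confines all curves throughout the path. Deformation invariance of the Fukaya category now gives the result. ∎

The lemma has three consequences.

- $\mathcal F_m$ is quasi-isomorphic to the corresponding full subcategory of $\mathcal F_{m+1}$. Put $A'=\bigcup H^*\mathcal F_m$.
- Handleslide invariance holds for all $m$, since a handleslide takes place in a disc with two arcs and four marked points.
- For adjacent $a,b$, the full subcategories of $A'$ and $A$ on $\{a,b\}$ are isomorphic over $\mathbb Z$.

For the last statement, each common cup contributes a tensor factor $H^*(S^2)$. The remaining factor is either $H^*\mathcal F_4$ with $n=2$, given by (F2), or the algebra of two spheres meeting once, given by Poincaré duality.

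### 4.2. Identifying the lattice

**Proposition 4.2.** *There is an object-preserving graded isomorphism $A'\cong A$ over $\mathbb Z$.*

*Proof.* By handleslides, move the arcs of $b$ to their mirror images in the lower half-plane. The intersection points of $L_a$ and $L_b$ are then transverse, and are indexed by the $n$-sets in (A1). By (F3), their number is the rank of the rational Floer cohomology. So the differential vanishes, and $A'_{ab}$ is free.

Fix $m$. Choose $M$ so that every path of length at most $2n$ starting in $A_m$ stays in $A_M$. Use (F3) to regard $H^*\mathcal F_M$ as a lattice in $A_M\otimes\mathbb Q$.

The square-zero elements of degree two in $A_{aa}\otimes\mathbb Q$ are the multiples of the individual $x_\gamma$. So $A'_{aa}=H^*((S^2)^n)$ is generated by elements $s_{a\gamma}x_\gamma$, with $s_{a\gamma}\in\mathbb Q_{>0}$. For adjacent $a,b$, write $(A'_{ab})_1=\mathbb Z\,t_{ab}g_{ab}$ with $t_{ab}>0$.

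The integral isomorphism on $\{a,b\}$ and (A2) show that $s_{a\gamma}=t_{ab}t_{ba}$ for each cup $\gamma$ changed by the surgery. It also gives $A'_{aa}g_{ab}=g_{ab}A'_{bb}$, so $s_{a\gamma}=s_{b\gamma}$ for each common cup.

The adjacency graph is connected, and any two cups of the diagram $(12)(34)\cdots$ can be joined by a surgery. So all the $s_{a\gamma}$ equal one number $s$. Apply the automorphism of $A_M\otimes\mathbb Q$ that multiplies $(A_{ab})_j$ by $s^{-(j+\ell(a)-\ell(b))/2}$. We may then assume
$$A'_{aa}=A_{aa},\qquad t_{ab}t_{ba}=1.$$

Suppose $a\neq c$, $A_{ac}\ne0$, and $b,b'$ are both adjacent to $a$ and to $c$. Put $r=t_{ab}t_{bc}t_{cb'}t_{b'a}$. Then $r\,1_{ac}1_{ca}\in A'_{aa}=A_{aa}$, so $r\in\mathbb Z$ by (A1). Exchanging $b$ and $b'$ shows that $r^{-1}\in\mathbb Z$. Hence $r=1$, that is, $t_{ab}t_{bc}=t_{ab'}t_{b'c}$.

The substitution $g_{ab}\mapsto t_{ab}g_{ab}$ therefore preserves the quadratic relations. It defines an automorphism $\theta$ of $A_m\otimes\mathbb Q$ that fixes each $A_{aa}$ and sends $A_m$ into $A'$.

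Conversely, if $\theta(y)\in A'_{ab}$, then $yA_{ba}\subset A_{aa}$. The perfect pairing in (A1) gives $y\in A_{ab}$. Thus $\theta$ is an isomorphism $A_m\cong H^*\mathcal F_m$.

For each $m$ there are only finitely many such isomorphisms. Indeed, each is determined by signed permutations of the $x_\gamma$ and by signs on the $1_{ab}$. König's lemma gives a compatible sequence. ∎

## 5. Proof of Theorem A

The Floer complexes and their cohomology are free, so minimal models exist over $\mathbb Z$. A gauge transformation of a full subcategory extends to the whole category, by setting its other higher components to zero. By §4, we therefore obtain a minimal $A_\infty$-structure $\mathcal A$ on $A$ whose restriction $\mathcal A_m$ to $A_m$ is a model of $\mathcal F_m$ for each $m$.

**Step 1.** *For all $d$ and $m$, the structure $\mathcal A_m$ is gauge equivalent to one with $\mu^3=\dots=\mu^d=0$.*

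We use induction on $d$, for all $m$ simultaneously. The case $d=2$ is empty.

Let $d\geq3$. We may enlarge $m$, so by Theorem C we assume that $HH^{d,2-d}(K_m)$ is torsion-free. Take $M$ as in Lemma 2.1. By induction, arrange that $\mu^3=\dots=\mu^{d-1}=0$ on $A_M$. Then $\mu^d$ is a Hochschild cocycle.

By (F3), $\mathcal A_M\otimes\mathbb Q$ is formal. Transporting the Euler derivation gives a Hochschild cocycle of $\mathcal A_M\otimes\mathbb Q$ with no constant term, whose linear term is the Euler derivation. The arity $d$ part of its cocycle equation says that $(d-2)\mu^d$ is a coboundary over $\mathbb Q$, as in [AS1, §2].

So $[\mu^d]\in HH^{d,2-d}(A_M;\mathbb Z)$ is torsion. Its restriction to $A_m$ factors through a torsion-free group, and hence vanishes. A gauge transformation of arity $d-1$ now removes $\mu^d$ on $A_m$.

**Step 2.** Fix $m$, and choose $d_0\geq2$ such that $HH^d(A,K_m)=0$ for $d>d_0$. We extend the projection $A\to K_m$ to an $A_\infty$-functor $F:\mathcal A\to K_m$.

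By local finiteness, the functor equations of arity at most $d_0$ involve only objects of some $A_M$. Step 1 solves them: compose the gauge transformation of $\mathcal A_M$ with the projection.

For $d>d_0$, the equation of arity $d$ prescribes the coboundary of $F^{d-1}$. The prescribed value is a cocycle determined by the lower components. Since $HH^d(A,K_m)=0$, the equation can be solved.

The restriction of $F$ to $\mathcal A_m$ lands in $A_m\subset K_m$, and its linear term is the identity. It is the required quasi-isomorphism. ∎

## 6. Proof of Theorem B

Let $\Bbbk$ be $\mathbb Z$ or a field, and fix a formality map. It identifies the triangulated envelope $\mathcal D$ of $\mathcal F_{2n}$ with the homotopy category of twisted complexes over $A_{2n}$. The object $L_a$ corresponds to the projective module $P_a$.

A bounded complex of graded projective modules totalizes to a twisted complex. Morphisms between such complexes have a homological degree and an internal degree. We call the internal degree the *weight*. The Floer degree is the sum of the two.

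Khovanov [Kh] constructs mutually inverse complexes of graded bimodules
$$R_i=\big(U_i\langle1\rangle\to A_{2n}\big),\qquad R_i^{-1}=\big(A_{2n}\to U_i\langle-1\rangle\big).$$
Here $A_{2n}$ is in homological degree zero and $U_i$ is the cup-cap bimodule. For a braid word $\sigma$, the complex $\mathrm{Hom}(P_a,R_\sigma P_b)$ is, up to shifts, the Khovanov complex of $\sigma$ closed off by $a$ and $b$.

If $a$ contains the cup $(i,i+1)$, then $R_i^{\pm1}P_a\cong P_a[\mp1]$ in $\mathcal D$. Otherwise $R_iP_a$ is the cone in (3), and $R_i^{-1}P_a$ is a shift of the cone of $g_{ba}$.

### 6.1. The braid action on objects

**Lemma 6.1.** *The isomorphism (3) holds over $\mathbb Z$.*

*Proof.* The three arc systems agree outside a disc with four marked points. By Lemma 4.1 and (F4), and after applying a braid, it suffices to treat $n=2$ with
$$\tau=\tau_2,\qquad a=(12)(34),\qquad b=(14)(23).$$
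The grading shifts are fixed by the rational statement. Put $X=\tau L_a$, and define $X'$ by the triangle
$$L_b[-1]\to L_a\xrightarrow{\ \iota\ }X'\xrightarrow{\ \varpi\ }L_b .$$

First work over an arbitrary field. Up to shifts, $\tau_1$ takes the pair $(L_a,X)$ to $(L_a,L_b)$. So $\mathrm{Hom}^*(L_a,X)$ is generated over $A_{aa}$ by one element $\eta$. By the rational statement, $\eta$ has degree zero.

By duality, $\mathrm{Hom}^1(X,L_a)=0$. Also $\mathrm{Hom}^1(L_b,X)=\mathrm{Hom}^0(L_b,L_a)=0$. Hence there are morphisms
$$f:X'\to X,\quad f\iota=\eta,\qquad\qquad f':X\to X',\quad\varpi f'=\tau(g_{ba}).$$
We claim that $f'f\neq0$.

Add a fifth marked point, and put $c=(12)(45)$ and $d=(23)(45)$. By (A2),
$$g_{ba}g_{ac}=1_{bc}\ne0,\qquad g_{ab}g_{bd}=1_{ad}\ne0.$$
The first identity shows that $f'\tau(g_{ac})\in\mathrm{Hom}^1(\tau L_c,X')$ is nonzero. The second, together with $(A_{ad})_1=0$, shows that $\mathrm{Hom}^1(L_d,X')=0$.

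On $L_c$, the map $\tau$ acts by an ordinary Dehn twist in the first factor. So Lemma 4.1 and (F4) give a triangle
$$L_d[-1]\to L_c\to\tau L_c\to L_d .$$
It follows that $f'\tau(g_{ac})$ restricts to a nonzero element of $\mathrm{Hom}^1(L_c,X')$. This space is spanned by $\iota g_{ac}$.

Thus $\iota g_{ac}$ factors through $f'$, and so does $\iota g_{ac}g_{ca}=\iota x_{(34)}$. This last element is nonzero, because the kernel of $\iota$ on $(A_{aa})_2$ is spanned by $x_{(12)}+x_{(34)}$. Since $\eta$ generates $\mathrm{Hom}^*(L_a,X)$, we get $f'\eta\ne0$. This proves the claim.

Both $X$ and $X'=R_2P_a$ have one-dimensional $\mathrm{End}^0$. So $X\cong X'$ over every field.

By universal coefficients, the integral groups $\mathrm{Hom}^0(X',X)$ and $\mathrm{Hom}^0(X,X')$ are both $\mathbb Z$, and their generators reduce to isomorphisms modulo every prime. The composites of these generators are therefore $\pm1$. ∎

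**Proposition 6.2.** *For every braid word $\sigma$ and every $a$, we have $\tau_\sigma L_a\cong R_\sigma P_a$ in $\mathcal D$.*

*Proof.* By Lemma 6.1, $\tau_i$ preserves $\mathcal D$. Applying $\tau_i^{-1}$ to the same triangles shows that $\tau_i^{-1}$ does too.

Let $G$ be the group of exact autoequivalences of $\mathcal D$ that fix each $P_a$ up to isomorphism. Lemma 6.1 and (F2) say that $R_i^{-1}\tau_i\in G$.

Each $R_i^{\pm1}P_a$ is a shift of $P_a$, or a shift of the cone on a generator of a free rank one morphism group between two projectives. So its isomorphism class is fixed by $G$. This says that $R_i$ normalizes $G$.

By induction on word length, $\tau_\sigma\in R_\sigma G$. Evaluating on $P_a$ gives the result. ∎

### 6.2. Parts 1 and 2

Apply Proposition 6.2 to $\sigma=\beta\times1$. The Floer complex is homotopy equivalent to the totalized Khovanov complex of $\kappa$.

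In the conventions that give the shift $n+w$, the twist $\tau_i$ is a negative crossing. Consider a Khovanov generator of homological degree $i$. Let $\epsilon$ be the number of its circles labelled $1$ minus the number labelled $x$. Its Jones degree is $j=\epsilon+i+w$, and its Floer degree is $n-\epsilon$. Hence
$$\text{Floer degree}=i-j+n+w,\qquad\text{weight}=-j+n+w.\tag{4}$$
Taking $\Bbbk=\mathbb Z$ and tensoring the homotopy equivalence with $R$ proves part 1.

A *lift* of a Lagrangian is a complex of graded projectives whose totalization is isomorphic to it. Proposition 6.2 provides a lift of every $\tau_\sigma L_a$.

An isomorphism between two lifts generates the rank one group $\mathrm{Hom}^0$, so it is homogeneous for the weight. The induced weight grading on Floer cohomology is therefore independent of the lifts, up to an overall shift. By (4), it is $-j$ up to a constant.

To fix the constant, put $J(q)=\sum(-1)^iq^j\operatorname{rank}Kh^{i,j}(\kappa)$. If $\kappa$ has $l$ components, then
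$$J(1)=2^l,\qquad J'(1)=3\cdot2^l\,\mathrm{lk}(\kappa).\tag{5}$$
To see the second identity, differentiate the skein relation $q^{-2}J_+-q^2J_-=(q^{-1}-q)J_0$ at $q=1$. The difference $J'_+(1)-J'_-(1)$ is zero at a self-crossing and $3\cdot2^l$ at any other crossing. For an unlink, $J'(1)=0$.

All Jones degrees have the parity of $l$, so $(-1)^k=(-1)^l(-1)^i$. By (5), the normalization in part 2 holds for $r=-j$ and for no other shift of it. This proves part 2.

### 6.3. Part 3

Two formality maps differ by an $A_\infty$-automorphism $g$ of $A_{2n}$. Its component $g^d$ has weight $1-d$.

Let $X$ be a lift for the first formality map. Let $X_1$ be the graded complex obtained from $X$ by applying the algebra automorphism $g^1$. The differential of the twisted complex $g(X)$ is that of $X_1$, plus terms of negative weight.

So $\hom(X_1,g(X))$ has a finite filtration by weight, with associated graded complex $\hom(X_1,X_1)$. The cohomology of the latter is $H^*((S^2)^n)$, which lies in even degrees. The spectral sequence therefore degenerates.

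Hence the identity lifts to an isomorphism $X_1\to g(X)$ of the form $1+(\text{negative weight})$. Thus $X_1$ is a lift for the second formality map.

The two resulting descriptions of Floer cohomology differ by $g^1$ plus terms that lower weight. They have the same bigraded ranks, so they have the same normalization. They therefore define the same increasing filtration.

### 6.4. Part 4

The endomorphism $\Phi$ is induced by a degree one Hochschild cocycle $b$ of the Fukaya category, together with equivariant structures on the two Lagrangians. Changing these structures, or changing $b$ by a coboundary, changes $\Phi$ by a scalar.

In characteristic zero, Abouzaid and Smith construct a formality map that carries the class of $b|_{\mathcal F_{2n}}$ to the Euler class [AS1; AS2, §2].

On complexes of graded projectives, multiplication by the weight is a Hochschild cocycle extending the Euler derivation. By Proposition 6.2, our Lagrangians lie in the triangulated envelope of $\mathcal F_{2n}$. By Morita invariance of Hochschild cohomology, $b$ is therefore cohomologous to the weight cocycle on the category containing them as well.

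So $\Phi$ acts on Jones degree $j$ as the scalar $-j+c$, for a single constant $c$. Taking supertraces and using (5) gives $\operatorname{str}(\Phi)/\chi=c-3\,\mathrm{lk}(\kappa)$. This completes the proof of Theorem B. ∎

**Remark.** The argument applies unchanged to any pair $(\tau_\sigma L_a,\tau_{\sigma'}L_b)$, up to the overall shift in Floer degree. It therefore covers arbitrary bridge diagrams, which is the setting of [Ch], with the same formula for $c$.
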